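\documentclass{amsart}
\usepackage{amsmath,amssymb,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{conclusion}[theorem]{Conclusion}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\cf}{\operatorname{cf}}
\newcommand{\pp}{\operatorname{pp}}
\newcommand{\up}{{\rm up}}
\newcommand{\dn}{{\rm dn}}
\newcommand{\ga}{\mathfrak a}
\newcommand{\gA}{\mathfrak A}
\newcommand{\cA}{\mathscr A}
\newcommand{\cB}{\mathscr B}
\newcommand{\stage}[1]{\medskip\noindent\underline{Stage #1}:}

\begin{document}

\title{Colouring of successor of singular with no triangles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Erd\H{o}s, Hajnal and Rado derived
$\mu^+\nrightarrow(\mu^+,(3)_{\cf(\mu)})^2$ for singular $\mu$ from
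$2^\mu=\mu^+$. We prove it with no assumption on cardinal arithmetic, and
in every cofinality, unless $\mu$ is both a J\'onsson cardinal and a limit
of weakly inaccessible J\'onsson cardinals. Even then it holds if
$\pp(\mu)=\mu^+$ or if $\mu^+$ has a non-reflecting stationary subset.
\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

We prove a colouring theorem for successors of singular cardinals. It gives
a graph on $\mu^+$ which has no independent set of cardinality $\mu^+$ and
is the union of $\cf(\mu)$ triangle-free graphs.

Strong colourings of successor cardinals were first built from GCH, see
\cite{EHR}. For successors of regular cardinals, the walks of Todorcevic
\cite{To} replaced cardinal arithmetic. Shelah extended the method to
colourings which are constant on products of infinite sets, see
\cite[Ch.III, \S4]{Sh:g}. In \cite{Sh:1163} he reached
$\Pr_1(\partial^+,\partial^+,\partial^+,\partial)$ for regular uncountable
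$\partial$, from a non-reflecting stationary set of ordinals of cofinality
$<\partial$.

For the relation $\mu^+\nrightarrow(\mu^+,(3)_{\cf(\mu)})^2$ the classical
proof uses $2^\mu=\mu^+$, see \cite{EHR} and \cite[20.2]{EHMR}. Problem 5
of Erd\H{o}s and Hajnal \cite{EH} asks for a proof without GCH when
$\mu=\aleph_\omega$. The closest earlier work is that of Garti, Hayut and
Shelah \cite{GHS}. Lifting colourings along scales, they show that the
relation is consistent with $\mu$ strong limit and $2^\mu>\mu^+$, also for
$\mu=\aleph_\omega$. They ask whether the positive relation can hold at a
strong limit singular cardinal, and whether it can hold at $\aleph_\omega$.

\noindent
Recall:

\begin{definition}\label{def}
1) $\lambda\nrightarrow(\lambda,(3)_\kappa)^2$, for $\kappa$ infinite,
means that some $\mathbf c:[\lambda]^2\to\kappa$ has no homogeneous set of
cardinality $\lambda$ in colour $0$, and no homogeneous triple in any other
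colour. Equivalently, there are $\kappa$ triangle-free graphs on $\lambda$
such that each $X\in[\lambda]^\lambda$ includes an edge of one of them.

\noindent
2) For $\mu$ singular, $\pp(\mu)$ is the supremum of the cardinals
$\cf(\prod\ga/U)$. Here $\ga\subseteq\mu$ is an unbounded set of $\cf(\mu)$
regular cardinals, and $U$ is an ultrafilter on $\ga$ containing the
co-bounded sets.

\noindent
3) $\lambda$ is J\'onsson when every algebra on $\lambda$ with countably
many finitary functions has a proper subalgebra of cardinality $\lambda$.
\end{definition}

Our result concerns all singular cardinals.

\begin{theorem}\label{main}
Let $\mu$ be singular. Then
$\mu^+\nrightarrow(\mu^+,(3)_{\cf(\mu)})^2$ provided that at least one of
the following holds:
\begin{enumerate}
\item[(a)] $\pp(\mu)=\mu^+$;
\item[(b)] $\mu$ is not J\'onsson;
\item[(c)] $\mu$ is not a limit of weakly inaccessible J\'onsson cardinals;
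\item[(d)] some stationary subset of $\mu^+$ does not reflect.
\end{enumerate}
\end{theorem}

\begin{conclusion}\label{concl}
In ZFC, $\mu^+\nrightarrow(\mu^+,(3)_{\cf(\mu)})^2$ for every singular
$\mu$ which is not a limit of weakly Mahlo cardinals.
\end{conclusion}

So the relation holds for $\mu=\aleph_\omega$, $\aleph_{\omega_1}$ and the
first fixed point of the aleph function, whatever the values of the
continuum function. Clause (a) covers the theorem of \cite{EHR}. The
negations of (a), (c), (d) are also known necessary conditions for $\mu^+$
to be J\'onsson; on that problem see \cite{Ei1}, \cite{Ri}. We do not decide
the case in which all four clauses fail.

There are two constructions. When $\pp(\mu)=\mu^+$ we lift colourings of
successors of regular cardinals, obtained by the method of \cite{Sh:1163};
this is \S1 and \S2. When $\pp(\mu)>\mu^+$, the cardinals in a scale of
length $\mu^+$ are not known to carry any strong colouring. In \S3 we use
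instead the $\mu^{++}$-directedness of a product, together with a suitable
algebra on $\mu^+$. Such algebras are found in \S4.

\begin{fact}\label{facts}
1) (Ulam) If $\theta$ is a successor cardinal and $D$ is a proper
$\theta$-complete filter on $\theta$ containing the co-bounded sets, then
$\theta$ can be partitioned into $\theta$ many $D$-positive sets.

\noindent
2) (Shelah, \cite[Ch.I,II]{Sh:g}; see \cite{AM}) Let $\ga$ be a set of
regular cardinals with $|\ga|<\min(\ga)$, and $U$ an ultrafilter on $\ga$.
Then for some $\mathfrak b\in U$, the product $\prod\mathfrak b$ ordered
pointwise has cofinality $\cf(\prod\ga/U)$.

\noindent
3) The successor of a regular cardinal is not J\'onsson (Tryba \cite{Tr},
Woodin). If $\nu$ is singular and $\nu^+$ is J\'onsson, then $\nu$ is a
limit of regular J\'onsson cardinals. A weakly inaccessible J\'onsson
cardinal is weakly Mahlo. (The last two are due to Shelah,
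\cite[Ch.II,III]{Sh:g}; see also \cite{Ei1}.)
\end{fact}

\begin{notation}
1) A set of ordinals is \emph{closed} when it contains the supremum of each
of its non-empty subsets. For non-empty sets of ordinals, $u<v$ means that
each member of $u$ is below each member of $v$. We write $\exists^\lambda$
for ``there are $\lambda$ many''. The cardinal $\chi$ is regular and large
enough.

\noindent
2) Throughout, $\mu>\cf(\mu)=\kappa$, and $\langle\mu_l:l<\kappa\rangle$ is
an increasing sequence of regular cardinals with limit $\mu$ and
$\kappa<\mu_0$. The letters $x,y,z$ denote ordinals $<\mu^+$.
\end{notation}

\begin{definition}\label{system}
A \emph{system} is a sequence
$\bar A=\langle A_{x,l}:x<\mu^+,l<\kappa\rangle$ such that:
\begin{enumerate}
\item[(a)] $A_{x,l}\subseteq x+1$ is closed, contains $0$ and $x$, and has
cardinality $\le\mu_l$;
\item[(b)] $\langle A_{x,l}:l<\kappa\rangle$ is $\subseteq$-increasing with
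union $x+1$;
\item[(c)] if $y<x$ then $A_{y,l}\subseteq A_{x,l}$ for all large enough
$l$.
\end{enumerate}
\end{definition}

\begin{fact}\label{sysex}
For any sets $P_{x,l}\subseteq x+1$ with $|P_{x,l}|\le\mu_l$ there is a
system with $P_{x,l}\subseteq A_{x,l}$ for all $x,l$.
\end{fact}

\begin{proof}
By recursion on $x$. Write $x$ as an increasing union of sets $Q_l$
$(l<\kappa)$ with $|Q_l|\le\mu_l$, and let $A_{x,l}$ be the closure of
$\{0,x\}\cup\bigcup_{k\le l}P_{x,k}\cup\bigcup_{y\in Q_l}A_{y,l}$.
\end{proof}

\section{A colouring theorem for successor of regular}

In this section $\theta$ is an infinite successor cardinal,
$\theta<\partial=\cf(\partial)$ and $\lambda=\partial^+$.

\begin{definition}
1) A \emph{block} is a non-empty subset of $\lambda$ of cardinality
$<\theta$ which has a maximum.

\noindent
2) A set $\cA$ of pairs $(u,v)$ of blocks with $u<v$ is \emph{doubly
unbounded} when
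\[
(\forall\zeta<\lambda)(\exists\alpha<\lambda)(\forall\eta<\lambda)
(\exists(u,v)\in\cA)\,[\zeta<\min u,\ \max u=\alpha,\ \eta<\min v].
\]
\end{definition}

\begin{theorem}\label{reg}
There is $d:[\lambda]^2\to\theta\times\theta$ such that if (a) then (b),
where:
\begin{enumerate}
\item[(a)] $T\subseteq\lambda$ is unbounded, $\cA$ and $\cB_\alpha$
$(\alpha\in T)$ are doubly unbounded, and $\tau\in\theta\times\theta$;
\item[(b)] there are $\alpha\in T$, $(u_0,u_1)\in\cA$ and
$(v_0,v_1)\in\cB_\alpha$ such that $\{\alpha\}<u_0<v_0<u_1<v_1$ and $d$ is
constantly $\tau$ on each of
\[
\{\alpha\}\times u_0,\quad \{\max u_0\}\times v_0,\quad
\{\max v_0\}\times u_1,\quad \{\max u_1\}\times v_1 .
\]
\end{enumerate}
\end{theorem}

\begin{remark}
Stages A--C below adapt the proof in \cite{Sh:1163}: take the maximal label
along a walk, show that its possible values generate a filter, and split
the filter. We repeat the argument because $u_0$ may vary with $u_1$, and
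without cardinal arithmetic we cannot make it constant. This accounts for
the second index in $\circledast_1$.
\end{remark}

\begin{proof}
\stage{A}
Let $S=\{\delta<\lambda:\cf(\delta)=\partial\}$, and let
$h:\lambda\to\theta$ take each value on a stationary subset of $S$. Let
$e_{\beta+1}=\{\beta\}$. For limit $\beta$ let $e_\beta$ be a club of
$\beta$ disjoint from $S$; there is one because $\cf(\beta)\le\partial$.
For $\alpha<\beta$, the walk from $\beta$ to $\alpha$ is
$\beta=\beta_0>\dots>\beta_n=\alpha$, where
$\beta_{i+1}=\min(e_{\beta_i}\setminus\alpha)$. Put
$m(\alpha,\beta)=\max\{h(\beta_i):i<n\}$.
\begin{enumerate}
\item[$\odot_1$] If $\delta\in S$ and $\beta>\delta$, then for all large
enough $\alpha<\delta$ the walk from $\beta$ to $\alpha$ passes through
$\delta$, and
$m(\alpha,\beta)=\max\{m(\delta,\beta),m(\alpha,\delta)\}\ge h(\delta)$.
\end{enumerate}
[Why? For each $\xi>\delta$ on the walk from $\beta$ to $\delta$, the set
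$e_\xi\cap\delta$ is bounded in $\delta$, by the choice of $e_\xi$. Take
$\alpha$ above these finitely many bounds.]

For $\gamma<\delta\in S$ and $\varepsilon<\theta$, call a block $u$
\emph{$(\gamma,\delta,\varepsilon)$-fine} when $\delta<\min u$ and, for
every $\beta\in u$, we have $m(\delta,\beta)<\varepsilon$ and the equality
in $\odot_1$ holds for all $\alpha\in(\gamma,\delta)$. Increasing $\gamma$
or $\varepsilon$ preserves this. Since $|u|<\theta=\cf(\theta)<\cf(\delta)$:
\begin{enumerate}
\item[$\odot_2$] every block above $\delta\in S$ is
$(\gamma,\delta,\varepsilon)$-fine for some $\gamma<\delta$ and
$\varepsilon<\theta$.
\end{enumerate}

\stage{B}
A \emph{task} is a pair $(T,\bar u)$, where $T\subseteq\lambda$ is unbounded
and $\bar u=\langle u_{\zeta,\eta}:\zeta,\eta<\lambda\rangle$ is a matrix
of blocks with $\zeta<\min u_{\zeta,\eta}$. Let $M(T,\bar u)$ be the set of
$\varepsilon<\theta$ such that
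\[
(\exists\alpha\in T)(\exists^\lambda\zeta)(\exists^\lambda\eta)
(\forall\beta\in u_{\zeta,\eta})\,
[\alpha<\beta\text{ and }m(\alpha,\beta)=\varepsilon].
\]
\begin{enumerate}
\item[$\boxplus$] If $\sigma<\theta$ and $(T_i,\bar u^i)$ is a task for each
$i<\sigma$, then $\bigcap_{i<\sigma}M(T_i,\bar u^i)$ is unbounded in
$\theta$.
\end{enumerate}

To prove this, fix $\varepsilon_0<\theta$. For $\delta\in S$ there are
fewer than $\lambda$ pairs $(\gamma,\varepsilon)\in\delta\times\theta$. So
by $\odot_2$, for each $i$ there is one such pair satisfying
\[
(\exists^\lambda\zeta)(\exists^\lambda\eta)\,
[u^i_{\zeta,\eta}\text{ is }(\gamma,\delta,\varepsilon)\text{-fine}].
\]
Taking suprema, we get one pair which serves all $i<\sigma$. By Fodor's
lemma it is the same pair $(\gamma^*,\varepsilon^{\up})$ for all $\delta$
in a stationary set $S^{\up}\subseteq S$.

Next let $\delta\in S$ be a limit point of every $T_i$. As
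$\sigma<\theta<\cf(\delta)$, there is $\varepsilon<\theta$ such that for
every $i$ the set $\{\alpha\in T_i\cap\delta:m(\alpha,\delta)<\varepsilon\}$
is unbounded in $\delta$. One value $\varepsilon^{\dn}$ serves all $\delta$
in an unbounded set $S^{\dn}\subseteq S$.

Choose $\delta_2\in S$ above $\gamma^*$ with
$\delta_2=\sup(S^{\dn}\cap\delta_2)$ and
$h(\delta_2)>\varepsilon_0,\varepsilon^{\up},\varepsilon^{\dn}$. Choose
$\delta_3\in S^{\up}$ above $\delta_2$. By $\odot_1$ there is
$\delta_1\in S^{\dn}\cap(\gamma^*,\delta_2)$ with
$\varepsilon:=m(\delta_1,\delta_3)\ge h(\delta_2)$. For each $i$, by
$\odot_1$ again, there is $\alpha_i\in T_i\cap(\gamma^*,\delta_1)$ with
$m(\alpha_i,\delta_1)<\varepsilon^{\dn}$ and
$m(\alpha_i,\delta_3)=\varepsilon$. Then $m(\alpha_i,\beta)=\varepsilon$
for every member $\beta$ of a
$(\gamma^*,\delta_3,\varepsilon^{\up})$-fine block. So
$\varepsilon\in M(T_i,\bar u^i)$ for every $i$, and $\boxplus$ holds.

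\stage{C}
By $\boxplus$, the sets $M(T,\bar u)$ and the co-bounded sets generate a
proper $\theta$-complete filter on $\theta$. By \ref{facts}(1) there is
$F:\theta\to\theta\times\theta$ which maps each $M(T,\bar u)$ onto
$\theta\times\theta$. Let $d=F\circ m$.

Fix $\tau$. Write $\alpha\lhd u$ when $\alpha<\min u$ and $d$ is constantly
$\tau$ on $\{\alpha\}\times u$. We have proved:
\begin{enumerate}
\item[$\circledast_1$] for every task $(T,\bar u)$ there is $\alpha\in T$
such that
$(\exists^\lambda\zeta)(\exists^\lambda\eta)[\alpha\lhd u_{\zeta,\eta}]$.
\end{enumerate}
Call a set of blocks unbounded when their minima are unbounded in
$\lambda$. Using matrices which do not depend on $\eta$ we get:
\begin{enumerate}
\item[$\circledast_2$] if $T\subseteq\lambda$ is unbounded and $W$ is an
unbounded set of blocks, then $\{u\in W:\alpha\lhd u\}$ is unbounded for
some $\alpha\in T$.
\end{enumerate}

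\stage{D}
Assume clause (a). For $\zeta,\eta<\lambda$ choose $\alpha_\zeta$ and
$(u_{\zeta,\eta},u'_{\zeta,\eta})\in\cA$ with
$\zeta<\min u_{\zeta,\eta}$, $\max u_{\zeta,\eta}=\alpha_\zeta$ and
$\eta<\min u'_{\zeta,\eta}$. By $\circledast_1$ fix $\alpha\in T$ such that
$I=\{\zeta:(\exists^\lambda\eta)\,\alpha\lhd u_{\zeta,\eta}\}$ is
unbounded.

Choose $\beta_\xi$ and $(v_{\xi,\eta},v'_{\xi,\eta})\in\cB_\alpha$ in the
same way. By $\circledast_1$ applied to $\{\alpha_\zeta:\zeta\in I\}$, fix
$\zeta\in I$ such that
$J=\{\xi:(\exists^\lambda\eta)\,\alpha_\zeta\lhd v_{\xi,\eta}\}$ is
unbounded.

The set $W=\{u'_{\zeta,\eta}:\alpha\lhd u_{\zeta,\eta}\}$ is unbounded. By
$\circledast_2$ fix $\xi\in J$ such that
$W'=\{u\in W:\beta_\xi\lhd u\}$ is unbounded. Finally apply
$\circledast_2$ to $\{\max u:u\in W'\}$ and
$\{v'_{\xi,\eta}:\alpha_\zeta\lhd v_{\xi,\eta}\}$. We get $\eta,\eta'$ with
\[
\alpha\lhd u_{\zeta,\eta},\qquad \alpha_\zeta\lhd v_{\xi,\eta'},\qquad
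\beta_\xi\lhd u'_{\zeta,\eta},\qquad
\max u'_{\zeta,\eta}\lhd v'_{\xi,\eta'} .
\]
This is clause (b).
\end{proof}

\section{When $\pp(\mu)=\mu^+$}

\begin{theorem}\label{small}
$\mu^+\nrightarrow(\mu^+,(3)_\kappa)^2$ provided that for some $\ga$:
\begin{enumerate}
\item[(a)] $\ga\subseteq\mu$ is an unbounded set of successors of regular
cardinals;
\item[(b)] $\prod\ga$, ordered pointwise, has cofinality $\le\mu^+$.
\end{enumerate}
\end{theorem}

\begin{remark}\label{smallrem}
1) If $\pp(\mu)=\mu^+$ then there is such $\ga$. Apply \ref{facts}(2) to
$\{\mu_l^+:l<\kappa\}$ and an ultrafilter containing the co-bounded sets.

\noindent
2) Clause $\odot_2$(d) below is the pattern of Specker's triangle-free graph
\cite{Sp}. Here the triples being compared depend on the pair of vertices,
so the pattern alone does not exclude triangles. The colouring of \S1
excludes the remaining ones.
\end{remark}

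\begin{proof}
\stage{A} The graphs.

For $i<\kappa$ let $\theta_i=\mu_i^+$, and choose distinct
$\lambda_i\in\ga$ with $\lambda_i>\theta_i^+$. Let $d_i$ be given by
\ref{reg} for $\theta_i,\lambda_i$. Let $\{f_\gamma:\gamma<\mu^+\}$ be
cofinal in $\prod_{i<\kappa}\lambda_i$, and let $\bar A$ be a system. For
$l\le i<\kappa$ let
\[
D^{l,i}_x=\text{the closure of }\{f_\gamma(i):\gamma\in A_{x,l}\}.
\]
This is a closed subset of $\lambda_i$ of cardinality $\le\mu_l$. By
recursion on $x$ choose $j^i_x<\theta_i$ such that:
\begin{enumerate}
\item[$\odot_1$] $j^i_y<j^i_x$ for $y\in A_{x,i}\cap x$, and $d_i$ maps
$[D^{i,i}_x]^2$ into $j^i_x\times j^i_x$.
\end{enumerate}

We define one graph for each triple $k<l<i<\kappa$. When the triple is
fixed we write
\[
H_x=D^{k,i}_x\ \subseteq\ G_x=D^{l,i}_x\ \subseteq\ D_x=D^{i,i}_x,
\qquad j_x=j^i_x,\qquad d=d_i .
\]
Let $a_x(r)=\min(G_x\setminus(r+1))$ and $b_x(r)=\min(H_x\setminus(r+1))$,
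when these exist.
\begin{enumerate}
\item[$\odot_2$] We write $x\to y$ when $D_x\cap D_y\ne\emptyset$ and, for
$r=r(x,y):=\max(D_x\cap D_y)$:
\begin{enumerate}
\item[(a)] $j_x<j_y$;
\item[(b)] if $s\in D_x$ and $s>r$, then $d(\max(D_y\cap s),s)=(j_x,j_y)$;
\item[(c)] if $t\in D_y$ and $D_x\cap(r,t)\ne\emptyset$, then
$d(\max(D_x\cap t),t)=(j_x,j_y)$;
\item[(d)] $b_x(r)<a_y(r)<\max D_x<b_y(r)$, and all of these exist.
\end{enumerate}
\end{enumerate}
The maxima in (b), (c) exist because the sets are closed, $s\notin D_y$ and
$t\notin D_x$. The edges of the graph are the pairs $\{x,y\}$ with
$x\to y$.

\stage{B} There are no triangles.

By (a), a triangle can be listed so that $x\to y$, $y\to z$ and $x\to z$.
Then $j_x<j_y<j_z$. Let $p=r(x,y)$, $q=r(y,z)$ and $w=r(x,z)$.

\smallskip\noindent
\emph{Case 1}: $q<p$. As $p\in D_y$, we have $p\notin D_z$, so $p\ne w$.

If $w<p$, then $d(\max(D_z\cap p),p)$ is $(j_x,j_z)$ by (b) for $x\to z$,
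and is $(j_y,j_z)$ by (b) for $y\to z$. This is a contradiction.

If $p<w$, then $d(\max(D_y\cap w),w)$ is $(j_x,j_y)$ by (b) for $x\to y$.
Since $w\in D_z$ and $p\in D_y\cap(q,w)$, it is $(j_y,j_z)$ by (c) for
$y\to z$. This is again a contradiction.

\smallskip\noindent
\emph{Case 2}: $p\le q$. By (d) for the three edges,
\[
a_z(w)<\max D_x<b_y(p)\le b_y(q)<a_z(q).
\]
As $a_z(w)\in G_z$, this forces $a_z(w)\le q$. So $w<b_x(w)<a_z(w)\le q$.
In particular $q\notin D_x$, and (c) for $x\to z$ applies to $t=q$. Thus
for $s=\max(D_x\cap q)$ we have
\[
d(s,q)=(j_x,j_z).
\]
Now $p\le s$, because $p\in D_x$, $p\le q$ and $q\notin D_x$. If $p<s$,
then (c) for $x\to y$ gives $d(s,q)=(j_x,j_y)$, a contradiction. If $p=s$,
then $s,q\in D_y$, so $\odot_1$ gives $j_z<j_y$, a contradiction.

\stage{C} Choosing a graph for a given $X\in[\mu^+]^{\mu^+}$.

Let $\Delta_i$ be the set of $\delta\in(\theta_i,\lambda_i)$ of cofinality
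$\theta_i$ which have the form $N\cap\lambda_i$, for some
$N\prec(H(\chi),\in)$ to which $X$ and the sequences fixed in Stage A
belong. It is unbounded in $\lambda_i$.

By recursion on $(\xi,\zeta)\in\mu\times\mu$, ordered lexicographically,
choose $g_{\xi,\zeta}$ among the $f_\gamma$ such that:
\begin{enumerate}
\item[$(*)_1$] if $\xi,\zeta<\theta_i$, then some $\delta\in\Delta_i$ is
below $g_{\xi,\zeta}(i)$ and above $g_{\xi',\zeta'}(i)$ for all earlier
pairs $(\xi',\zeta')\in\theta_i\times\theta_i$.
\end{enumerate}
Then choose $g^*,g^{**}$ among the $f_\gamma$ such that for every $i$:
\begin{enumerate}
\item[$(*)_2$] $g_{\xi,\zeta}(i)<g^*(i)$ for all $\xi,\zeta<\theta_i$, and
$\Delta_i\cap(g^*(i),g^{**}(i))\ne\emptyset$.
\end{enumerate}
These choices are possible as $\theta_i<\lambda_i=\cf(\lambda_i)$. We have
used at most $\mu$ indices $\gamma$. Fix $y<z$ in $X$ above all of them.
Say that a function \emph{has level $\le l$} when it is $f_\gamma$ for some
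$\gamma\in A_{y,l}$.

Fix $k<\kappa$ such that $g^*,g^{**}$ have level $\le k$, and
$A_{y,l}\subseteq A_{z,l}$ for all $l\ge k$. Since $\theta_k$ is regular
and $>\kappa$, there are $l>k$ and $I\in[\theta_k]^{\theta_k}$ such that
$g_{\xi,0}$ has level $\le l$ for $\xi\in I$. Likewise, for each $\xi\in I$
there are $i_\xi>l$ and $J_\xi\in[\theta_l]^{\theta_l}$ such that
$g_{\xi,\zeta}$ has level $\le i_\xi$ for $\zeta\in J_\xi$. Shrinking $I$,
we may assume that $i_\xi=i$ for all $\xi\in I$.

From now on we use the graph of $(k,l,i)$. We have $H_y\subseteq H_z$,
$G_y\subseteq G_z$, $D_y\subseteq D_z$ and $j_y<j_z$. Write
$\gamma_{\xi,\zeta}=g_{\xi,\zeta}(i)$. As $|H_z|<|I|$, there are
$\xi<\xi'<\xi''$ in $I$ such that $H_z$ is disjoint from
$[\gamma_{\xi,0},\gamma_{\xi'',0}]$. As $|G_z|<|J_\xi|$, there are
$\zeta<\zeta'<\zeta''$ in $J_\xi$ such that $G_z$ is disjoint from
$[\gamma_{\xi,\zeta},\gamma_{\xi,\zeta''}]$. Choose
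$\delta_0,\dots,\delta_3\in\Delta_i$ with
\[
\gamma_{\xi,\zeta}<\delta_0<\gamma_{\xi,\zeta'}<\delta_1<
\gamma_{\xi,\zeta''}<\gamma_{\xi',0}<\delta_2<\gamma_{\xi'',0}<
g^*(i)<\delta_3<g^{**}(i),
\]
and let $N_n$ witness $\delta_n\in\Delta_i$. Since
$\cf(\delta_n)>|D_z|$, both $D_y\cap\delta_n$ and $D_z\cap\delta_n$ have
maxima. Let $r=\max(D_y\cap\delta_0)$ and
$\alpha^*=\max(D_z\cap\delta_1)$. Then:
\begin{enumerate}
\item[$(*)_3$] $r\in D_y\cap D_z$ and
$r<\delta_0\le b_y(r)<\delta_3<\max D_y$;
\item[$(*)_4$] $\delta_0<\alpha^*<\delta_1<a_z(r)<\delta_2<b_z(r)$.
\end{enumerate}
[Why? For $(*)_3$ use $g^*(i),g^{**}(i)\in H_y$. For $(*)_4$, note that
$\gamma_{\xi,\zeta},\gamma_{\xi,\zeta'}\in D_y$, so
$r\ge\gamma_{\xi,\zeta}$ and $\alpha^*\ge\gamma_{\xi,\zeta'}$. Also
$\gamma_{\xi',0}\in G_z$ and $g^*(i)\in H_z$. Now use the two intervals
missed by $G_z$ and $H_z$.]

\stage{D} Finding an edge inside $X$.

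Let $\cA$ be the set of pairs $u<v$ of blocks such that for some $x\in X$
\[
j_x=j_y,\qquad r\in D_x,\qquad D_x\setminus(r+1)=u\cup v,\qquad
b_x(r)\in u .
\]
For $\alpha\in(r,\lambda_i)$ let $\cB_\alpha$ be the set of pairs $u<v$ of
blocks such that for some $x\in X$
\[
j_x=j_z,\quad r,\alpha\in D_x,\quad D_x\setminus(\alpha+1)=u\cup v,\quad
a_x(r)\in u,\quad b_x(r)\in v .
\]
The ordinals $k,l,i,j_y,j_z,r$ are below $\delta_0$. Hence $\cA$ and the
sequence of the $\cB_\alpha$ belong to every $N_n$.
\begin{enumerate}
\item[$(*)_5$] Suppose that $n<n'$, that a set of pairs of blocks belongs to
$N_n\cap N_{n'}$, and that it has a member $(u,v)$ with
$\delta_n\le\min u$ and $\max u<\delta_{n'}\le\min v$. Then it is doubly
unbounded.
\end{enumerate}
[Why? Given $\varepsilon<\delta_n$, let $\alpha=\max u$. For each
$\eta<\delta_{n'}$ the set has a member $(u',v')$ with
$\varepsilon<\min u'$, $\max u'=\alpha$ and $\eta<\min v'$. By elementarity
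of $N_{n'}$ this holds for every $\eta<\lambda_i$. So each
$\varepsilon<\delta_n$ has a suitable $\alpha$, and by elementarity of
$N_n$ so does each $\varepsilon<\lambda_i$.]

By $(*)_3$, the pair
$(D_y\cap[\delta_0,\delta_3),\,D_y\setminus\delta_3)$ is in $\cA$. By
$(*)_4$, the pair $(D_z\cap[\delta_1,\delta_2),\,D_z\setminus\delta_2)$ is
in $\cB_{\alpha^*}$. So $\cA$ and $\cB_{\alpha^*}$ are doubly unbounded.
The set $T=\{\alpha:\cB_\alpha\text{ is doubly unbounded}\}$ belongs to
$N_0$ and contains $\alpha^*>\delta_0$, so it is unbounded in $\lambda_i$.

Apply \ref{reg} with $\tau=(j_y,j_z)$ to get $\alpha,u_0,v_0,u_1,v_1$. Let
$x\in X$ witness $(u_0,u_1)\in\cA$, and let $x'\in X$ witness
$(v_0,v_1)\in\cB_\alpha$. Since $\{r\}<\{\alpha\}<u_0<v_0<u_1<v_1$, we have
$r(x,x')=r$. Clause $\odot_2$(a) is clear. Clauses (b), (c) are the four
colour demands in \ref{reg}(b). Clause (d) holds because its four ordinals
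lie in $u_0,v_0,u_1,v_1$ respectively. So $x\to x'$.
\end{proof}

\section{When $\pp(\mu)>\mu^+$}

\begin{definition}\label{local}
An algebra $\gA$ on $\mu^+$ with at most $\kappa$ finitary functions is
\emph{locally J\'onsson} when for every club $E$ of $\mu^+$, for all large
enough $x<\mu^+$, we have: if $M$ is a subalgebra, $x\in M$, and
$\sup(M\cap\delta)=\delta$ for all $\delta\in E\cap x$, then
$\mu\subseteq M$.
\end{definition}

\begin{theorem}\label{large}
$\mu^+\nrightarrow(\mu^+,(3)_\kappa)^2$ provided that:
\begin{enumerate}
\item[(a)] $\pp(\mu)>\mu^+$;
\item[(b)] there is a locally J\'onsson algebra $\gA$ on $\mu^+$.
\end{enumerate}
\end{theorem}

\begin{remark}
The functions in Stage A are chosen as in Shelah's construction of what are
now called better scales, see \cite[Ch.II, \S1]{Sh:g}. We do not need an
exact upper bound for them.
\end{remark}

\begin{proof}
\stage{A} Records and boxes.

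Fix $\ga,U$ as in \ref{def}(2) with $\cf(\prod\ga/U)>\mu^+$, and a system
$\bar A$. ``Almost all $\nu$'' refers to $U$. By recursion on
$\gamma<\mu^+$ choose $f_\gamma\in\prod\ga$ such that:
\begin{enumerate}
\item[$\odot_1$] for every $x<\mu^+$ and $l<\kappa$, for almost all $\nu$,
we have $f_\beta(\nu)<f_\gamma(\nu)$ for all $\beta\in A_{x,l}\cap\gamma$.
\end{enumerate}
[Why is this possible? For $\nu>\mu_l$, the supremum of these
$f_\beta(\nu)$ is below $\nu$. So we only have to bound $\mu^+$ members of
$\prod\ga$ modulo $U$.]

In particular $f_\beta<_Uf_\gamma$ when $\beta<\gamma$.

The following notions depend on $l<\kappa$. Call $\gamma\in A_{x,l}$ a
\emph{$\nu$-record of $x$} when $f_\beta(\nu)<f_\gamma(\nu)$ for all
$\beta\in A_{x,l}\cap\gamma$. By $\odot_1$, each member of $A_{x,l}$ is a
$\nu$-record of $x$ for almost all $\nu$.

A \emph{box} is a finite sequence $B=\langle(\nu_i,I_i):i<n\rangle$, where
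$\nu_i\in\ga$ and $I_i\subseteq\nu_i$ is an interval. There are $\mu$
boxes. Suppose $r\in A_{x,l}\cap x$, and let
$s_x=\min(A_{x,l}\setminus(r+1))$. Over $r$ we say:
\begin{enumerate}
\item[$\odot_2$]
\begin{enumerate}
\item[(a)] $x$ \emph{lies in} $B$ when for each $i<n$: both $r$ and $x$ are
$\nu_i$-records of $x$, and $f_\gamma(\nu_i)\in I_i$ for every
$\nu_i$-record $\gamma>r$ of $x$;
\item[(b)] $x$ \emph{surrounds} $B$ when for each $i<n$: all of $r,s_x,x$
are $\nu_i$-records of $x$, and
$I_i\subseteq(f_{s_x}(\nu_i),f_x(\nu_i))$.
\end{enumerate}
\end{enumerate}

A \emph{reading} $\rho$ consists of a term $F$ of $\gA$ in $n+1$ variables
and a sequence $\langle(\nu_i,k_i):i<n\rangle$ from $\ga\times\kappa$.
There are $\kappa$ readings. Define $\rho_x:\prod_{i<n}\nu_i\to\mu^+$ by
\[
\rho_x(\zeta_0,\dots,\zeta_{n-1})=F(x,t_0,\dots,t_{n-1}),\qquad
t_i=\min\{t\in A_{x,k_i}:f_t(\nu_i)>\zeta_i\},
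\]
where $\min\emptyset=0$. A \emph{$\rho$-box} is a box with the same
sequence $\langle\nu_i:i<n\rangle$.

\stage{B} The graphs.

We define one graph for each $(l,\nu_*,\rho,\rho')$, where $l<\kappa$,
$\nu_*\in\ga$ and $\rho,\rho'$ are readings. Write $j_x=f_x(\nu_*)$. For
$r\in A_{x,l}\cap A_{y,l}$ with $r<x,y$, let $R_\rho(x,y,r)$ mean that
there is a $\rho$-box $B=\langle(\nu_i,I_i):i<n\rangle$ such that, over
$r$:
\begin{center}
$y$ lies in $B$,\quad $x$ surrounds $B$,\quad $\rho_x$ is constantly $j_y$
on $\prod_{i<n}I_i$.
\end{center}
For $x<y$ let $r(x,y)=\max(A_{y,l}\cap(x+1))$.
\begin{enumerate}
\item[$\odot_3$] For $x<y$, the pair $\{x,y\}$ is an edge when $j_x\ne j_y$,
the ordinal $r=r(x,y)$ belongs to $A_{x,l}\cap x$, and both
$R_\rho(x,y,r)$ and $R_{\rho'}(y,x,r)$ hold.
\end{enumerate}

Suppose that $x<y<z$ is a triangle. Let $p=r(x,y)$, $q=r(y,z)$ and
$w=r(x,z)$. Clearly $w\le q$. If $w=q$, then $q\in A_{y,l}\cap x$, so
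$q\le p$. Hence there are three cases. Below, $\nu_i$ and $\nu'_i$ are the
cardinals occurring in $\rho$ and $\rho'$ respectively.

\smallskip\noindent
\emph{Case 1}: $w<q$. As $q\in A_{z,l}$, we have $q>x>p$. By
$R_\rho(y,z,q)$, the ordinal $q$ is a $\nu_i$-record of both $y$ and $z$,
for every $i$. So $\langle f_q(\nu_i)\rangle_i$ belongs to the products of
the boxes witnessing $R_\rho(x,y,p)$ and $R_\rho(x,z,w)$. Applying $\rho_x$
gives $j_y=j_z$, a contradiction.

\smallskip\noindent
\emph{Case 2}: $w=q<p$. By $R_{\rho'}(y,x,p)$, the ordinal $p$ is a
$\nu'_i$-record of both $x$ and $y$, for every $i$. So
$\langle f_p(\nu'_i)\rangle_i$ belongs to the products of the boxes
witnessing $R_{\rho'}(z,x,w)$ and $R_{\rho'}(z,y,q)$. Applying $\rho'_z$
gives $j_x=j_y$, a contradiction.

\smallskip\noindent
\emph{Case 3}: $w=q=p$. By $R_\rho(y,z,p)$, for every $i$ the ordinals
$s_y,y$ are $\nu_i$-records of $y$, and
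$f_{s_y}(\nu_i)<f_z(\nu_i)<f_y(\nu_i)$. The two outer values belong to the
interval $I_i$ of the box witnessing $R_\rho(x,y,p)$, so $f_z(\nu_i)$ does
too. Thus $\rho_x(\langle f_z(\nu_i)\rangle_i)=j_y$. By $R_\rho(x,z,p)$
this value is $j_z$, a contradiction.

So all the graphs are triangle-free.

\stage{C} Large sets.

For $l<\kappa$ and $r<\mu^+$ let $V_{l,r}=\{x:r\in A_{x,l}\cap x\}$. Call
$Y\subseteq V_{l,r}$ \emph{large} when for unboundedly many $s<\mu^+$ the
set $\{x\in Y:s_x=s\}$ is unbounded in $\mu^+$. Otherwise call it
\emph{small}. A union of $\mu$ small sets is small.

Let $X\in[\mu^+]^{\mu^+}$ be given.
\begin{enumerate}
\item[$(*)_1$] For some $l,r$ the set $X\cap V_{l,r}$ is large.
\end{enumerate}
[Why? Otherwise there is a club $C$ of non-zero ordinals with the following
property. If $\delta<\delta'$ are in $C$, $r<\delta\le s<\delta'$, $x\in X$,
and $r,s$ are consecutive members of some $A_{x,l}$, then $x<\delta'$.
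Choose $\zeta$ with $|C\cap\zeta|=\mu$, then $\delta'\in C$ above $\zeta$,
then $x\in X$ above $\delta'$. Let $l$ be such that $\zeta\in A_{x,l}$, and
pick $\delta\in(C\cap\zeta)\setminus A_{x,l}$. As $A_{x,l}$ is closed,
$r=\max(A_{x,l}\cap\delta)$ exists. The next member $s$ of $A_{x,l}$ lies
in $(\delta,\zeta]$. So $x<\delta'$, a contradiction.]

Fix such $l,r$ for the rest of the proof.
\begin{enumerate}
\item[$(*)_2$] For some $\nu_*\in\ga$ and $j\ne j'$, both
$\{x\in X\cap V_{l,r}:f_x(\nu_*)=j\}$ and
$\{x\in X\cap V_{l,r}:f_x(\nu_*)=j'\}$ are large.
\end{enumerate}
[Why? Remove from $X\cap V_{l,r}$ all the small sets of this form, for all
$\nu_*$ and $j$. What remains is large, so it has two members $x\ne y$.
Take $\nu_*$ with $f_x(\nu_*)\ne f_y(\nu_*)$.]

\stage{D} The main point is:
\begin{enumerate}
\item[$\boxplus$] if $Y,Z\subseteq V_{l,r}$ are large and $j^*<\mu$, then
there are a reading $\rho$, a $\rho$-box
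$B=\langle(\nu_i,I_i):i<n\rangle$ and large sets $Y'\subseteq Y$,
$Z'\subseteq Z$ such that:
\begin{enumerate}
\item[(a)] every $z\in Z'$ lies in $B$;
\item[(b)] every $y\in Y'$ surrounds $B$, and $\rho_y$ is constantly $j^*$
on $\prod_{i<n}I_i$.
\end{enumerate}
\end{enumerate}

For a box $B$ let $Z_B$ be the set of $z\in Z$ which lie in $B$. After
removing from $Z$ all the small sets $Z_B$, we may assume that each $Z_B$
is empty or large. Let $E$ be a club of $\mu^+$ such that:
\begin{enumerate}
\item[$(*)_3$] if $\delta<\delta'$ are in $E$ and $Z_B\ne\emptyset$, then
some $z\in Z_B$ satisfies $\delta<s_z\le z<\delta'$.
\end{enumerate}
Let $E'$ be the club of those $\delta^*>0$ such that for every
$\zeta<\delta^*$ there is $\zeta'<\delta^*$ with
$|E\cap(\zeta,\zeta')|=\mu$.

For $y\in Y$, call $t$ \emph{marked} when there are $k<\kappa$ and
$\delta<\delta'$ in $E\cap(s_y,y)$ such that
\[
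A_{y,k}\cap[\delta,\delta']=\emptyset\quad\text{and}\quad
t=\min(A_{y,k}\setminus\delta).
\]
\begin{enumerate}
\item[$(*)_4$] The marked ordinals are unbounded in every
$\delta^*\in E'\cap(s_y,y)$.
\end{enumerate}
[Why? Given $\zeta\in[s_y,\delta^*)$, take $\zeta'<\delta^*$ with
$|E\cap(\zeta,\zeta')|=\mu$, and $k$ with $\zeta'\in A_{y,k}$. Inside
$(\zeta,\zeta')$ there are $\mu$ disjoint intervals $[\delta,\delta']$ with
$\delta<\delta'$ in $E$. One of them misses $A_{y,k}$, and it yields a
marked ordinal in $(\zeta,\zeta']$.]

Apply \ref{local} to the club $E'\setminus(s+1)$, for each $s<\mu^+$. It
follows that for all $y\in Y$ outside a small set, $j^*$ belongs to the
subalgebra generated by $y$ and its marked ordinals. Fix such $y$, and
write
\[
j^*=F(y,t_0,\dots,t_{n-1}),
\]
where $F$ is a term and $t_i$ is marked, as witnessed by
$k_i,\delta_i,\delta'_i$.

By recursion on $i\le n$ we choose boxes $B_i$ of length $i$, each
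extending the previous one, with $Z_{B_i}\ne\emptyset$. For the empty box,
$Z_{B_0}=Z$. Given $B_i$ with $i<n$, use $(*)_3$ to choose $z\in Z_{B_i}$
with $\delta_i<s_z\le z<\delta'_i$. By $\odot_1$, almost all $\nu$ satisfy:
\begin{enumerate}
\item[$(\alpha)$] $r,z$ are $\nu$-records of $z$, and $r,s_y,y$ are
$\nu$-records of $y$;
\item[$(\beta)$] $f_{s_y}(\nu)<f_{\delta_i}(\nu)<f_{s_z}(\nu)$ and
$f_z(\nu)<f_{\delta'_i}(\nu)<\min\{f_{t_i}(\nu),f_y(\nu)\}$;
\item[$(\gamma)$] $f_\beta(\nu)<f_{\delta_i}(\nu)$ for all
$\beta\in A_{y,k_i}\cap\delta_i$.
\end{enumerate}
Let $\nu_i$ be such a $\nu$, let
$I_i=(f_{\delta_i}(\nu_i),f_{\delta'_i}(\nu_i))$, and form $B_{i+1}$ by
adding $(\nu_i,I_i)$ to $B_i$. If $\gamma>r$ is a $\nu_i$-record of $z$,
then $f_{s_z}(\nu_i)\le f_\gamma(\nu_i)\le f_z(\nu_i)$, so
$f_\gamma(\nu_i)\in I_i$. Hence $z\in Z_{B_{i+1}}$, and the recursion
continues.

Let $B=B_n$, and let $\rho$ consist of $F$ and
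$\langle(\nu_i,k_i):i<n\rangle$. By $(\alpha)$ and $(\beta)$, $y$ surrounds
$B$. By $(\beta)$ and $(\gamma)$, for every $\zeta\in I_i$ the first
$t\in A_{y,k_i}$ with $f_t(\nu_i)>\zeta$ is $t_i$. So $\rho_y$ is
constantly $j^*$ on $\prod_{i<n}I_i$.

The pair $(\rho,B)$ depends on $y$, but there are only $\mu$ such pairs. So
it is constant on a large set $Y'\subseteq Y$. The set $Z'=Z_B$ is
non-empty, hence large. This proves $\boxplus$.

\stage{E} Finding an edge inside $X$.

Let $\nu_*,j,j'$ be as in $(*)_2$, and let $Y,Z$ be the two large sets
there. Apply $\boxplus$ to $(Y,Z,j')$, getting $\rho$ and large sets
$Y',Z'$. Apply it again to $(Z',Y',j)$, getting $\rho'$ and large sets
$Z''\subseteq Z'$, $Y''\subseteq Y'$. Choose $y\in Y''$, and then
$z\in Z''$ with $s_z>y$. Then $y<z$ and $r(y,z)=r$. Also
$j_y=j\ne j'=j_z$, and both $R_\rho(y,z,r)$ and $R_{\rho'}(z,y,r)$ hold. So
$\{y,z\}\subseteq X$ is an edge of the graph of $(l,\nu_*,\rho,\rho')$.
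\end{proof}

\section{Locally J\'onsson algebras}

We need a club guessing statement. It is a variant of those of Eisworth and
Shelah \cite{EiSh} and Eisworth \cite{Ei2}, and is proved by their method.

\begin{claim}\label{guess}
There is a system $\bar C$ such that for every club $E$ of $\mu^+$ there is
$x<\mu^+$ satisfying: for all large enough $l<\kappa$, the set
$C_{x,l}\cap E$ has a member of cofinality $>\mu_l$.
\end{claim}

\begin{proof}
Suppose not. Using \ref{sysex}, choose by recursion on
$\varepsilon<\kappa^+$ systems $\bar C^\varepsilon$ and clubs
$E_\varepsilon$ such that:
\begin{enumerate}
\item[(a)] $E_\varepsilon$ shows that $\bar C^\varepsilon$ is not as
required;
\item[(b)] if $\varepsilon<\varepsilon'$ and $t\in C^\varepsilon_{x,l}$,
then $t$ and $\sup(E_\varepsilon\cap t)$ belong to
$C^{\varepsilon'}_{x,l}$; if also $\cf(t)\le\mu_l$, then
$C^{\varepsilon'}_{x,l}$ includes a cofinal subset of $t$.
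\end{enumerate}
Let $E=\bigcap_{\varepsilon<\kappa^+}E_\varepsilon$, and fix $x$ with
$|E\cap x|=\mu$. By (a) there are $l<\kappa$ and an infinite
$I\subseteq\kappa^+$ such that, for $\varepsilon\in I$, the set
$C^\varepsilon_{x,l}\cap E_\varepsilon$ has no member of cofinality
$>\mu_l$.

Choose $\delta\in E\cap x$ outside
$\bigcup_{\varepsilon<\kappa^+}C^\varepsilon_{x,l}$, a set of cardinality
$\le\mu_l$. The ordinals
$t_\varepsilon=\min(C^\varepsilon_{x,l}\setminus\delta)$ are above $\delta$
and non-increasing in $\varepsilon$. So $t_\varepsilon=t_{\varepsilon'}=t$
for some $\varepsilon<\varepsilon'$ in $I$, and $C^{\varepsilon'}_{x,l}$ is
disjoint from $[\delta,t)$. As $\sup(E_\varepsilon\cap t)\ge\delta$, clause
(b) gives $\sup(E_\varepsilon\cap t)=t$, so $t\in E_\varepsilon$. Clause
(b) also gives $\cf(t)>\mu_l$. This contradicts $\varepsilon\in I$.
\end{proof}

\begin{theorem}\label{alg}
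There is a locally J\'onsson algebra on $\mu^+$ provided that at least one
of the following holds:
\begin{enumerate}
\item[(a)] $\mu$ is not J\'onsson;
\item[(b)] $\mu$ is not a limit of regular J\'onsson cardinals;
\item[(c)] some stationary $S\subseteq\mu^+$ does not reflect.
\end{enumerate}
\end{theorem}

\begin{remark}
For (b) and (c) we follow the known arguments that $\mu^+$ is not
J\'onsson, see \cite{Ei1}, \cite{EiSh}, \cite{Tr}. What has to be checked
is that they apply to the bounded subalgebras of \ref{local}.
\end{remark}

\begin{proof}
Expand $(H(\chi),\in)$ by a well-ordering and by constants for $\mu$, for
each $l<\kappa$, and for a system $\bar C$ as in \ref{guess}. In case (c)
we may assume that $S$ consists of limit ordinals, and we add a constant
for a partition $\langle S_\xi:\xi<\mu\rangle$ of $S$ into stationary sets.
The functions of $\gA$ are the restrictions to $\mu^+$ of the definable
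functions of this structure, with values outside $\mu^+$ replaced by $0$.
Every subalgebra then has the form $N\cap\mu^+$, where $N$ is an elementary
substructure. For such $N$:
\begin{enumerate}
\item[$(*)$] if $\nu\in N$ is an infinite cardinal which is not J\'onsson
and $|N\cap\nu|=\nu$, then $\nu\subseteq N$.
\end{enumerate}
[Why? Some algebra in $N$ witnesses that $\nu$ is not J\'onsson, and
$N\cap\nu$ is a subalgebra of it.]

Let $E$ be a club of $\mu^+$. Assume that $x\in N\cap\mu^+$ and that
$\sup(N\cap\delta)=\delta$ for all $\delta\in E\cap x$. We show that
$\mu\subseteq N$ if $x$ is above a bound which depends only on $E$.

\smallskip\noindent
\emph{Case} (a). Let $x$ be so large that $|E\cap x|=\mu$. Then
$|N\cap x|=\mu$. As $N$ contains a bijection between $x$ and $\mu$, also
$|N\cap\mu|=\mu$. Now use $(*)$.

\smallskip\noindent
\emph{Case} (b). Let $x$ be above the ordinal which \ref{guess} gives for
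$E$. By \ref{system}(c), for all large enough $l$ there is
$t\in C_{x,l}\cap E\cap x$ with $\nu:=\cf(t)>\mu_l$. The set
$C_{x,l}\cap t$ is bounded in $t$, so some $\zeta\in N\cap t$ is above all
its members. Hence $t=\min(C_{x,l}\setminus\zeta)\in N$. It follows that
$\nu\in N$, and that $N$ contains an increasing cofinal map from $\nu$ to
$t$. Since $\sup(N\cap t)=t$, the set $N\cap\nu$ is unbounded in $\nu$. If
$l$ is large enough then $\nu$ is not J\'onsson, so
$\mu_l\subseteq\nu\subseteq N$ by $(*)$. Thus $\mu\subseteq N$.

\smallskip\noindent
\emph{Case} (c). Let $x$ be so large that $E\cap x$ meets every $S_\xi$.
Given $\xi<\mu$, take $\delta\in S_\xi\cap E\cap x$, and let
$\delta^*\le x$ be the first ordinal in $N$ which is $\ge\delta$. Suppose
$\delta^*>\delta$. Then $\sup(N\cap\delta^*)=\delta<\delta^*$ and
$\delta\notin N$, so $\delta^*$ has uncountable cofinality. Hence $N$
contains a club $e$ of $\delta^*$ disjoint from $S$. By elementarity $e$ is
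unbounded in $\delta$, so $\delta\in e$, a contradiction. Thus
$\delta\in N$, and so $\xi\in N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} and Conclusion \ref{concl}]
If $\pp(\mu)=\mu^+$, use \ref{small} and \ref{smallrem}(1). Otherwise
$\pp(\mu)>\mu^+$, and by \ref{large} it suffices to verify one of the
clauses of \ref{alg}. Under \ref{main}(b) or \ref{main}(d) this is
immediate.

Under \ref{main}(c) we verify \ref{alg}(b). Suppose that $\mu$ is a limit
of regular J\'onsson cardinals. Given an infinite cardinal $\sigma<\mu$,
let $\lambda<\mu$ be the first regular J\'onsson cardinal above $\sigma^+$.
By \ref{facts}(3), $\lambda$ is not the successor of a regular cardinal. If
$\lambda=\nu^+$ with $\nu$ singular, then $\nu>\sigma^+$, and
\ref{facts}(3) contradicts the minimality of $\lambda$. So $\lambda$ is
weakly inaccessible. As $\sigma$ was arbitrary, \ref{main}(c) fails, a
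contradiction.

Finally, \ref{concl} follows from \ref{main}(c) and the last statement of
\ref{facts}(3).
\end{proof}

\begin{thebibliography}{Sh:1163}

\bibitem[AM10]{AM} U. Abraham and M. Magidor, \emph{Cardinal arithmetic},
in: Handbook of Set Theory, Springer, 2010.

\bibitem[Ei10a]{Ei1} T. Eisworth, \emph{Successors of singular cardinals},
in: Handbook of Set Theory, Springer, 2010.

\bibitem[Ei10b]{Ei2} T. Eisworth, \emph{Club-guessing, stationary
reflection, and coloring theorems}, Ann. Pure Appl. Logic \textbf{161}
(2010).

\bibitem[EiSh]{EiSh} T. Eisworth and S. Shelah, \emph{Successors of
singular cardinals and coloring theorems}, I: Arch. Math. Logic \textbf{44}
(2005), 597--618; II: arXiv:0806.0031.

\bibitem[EH71]{EH} P. Erd\H{o}s and A. Hajnal, \emph{Unsolved problems in
set theory}, in: Axiomatic Set Theory, Proc. Sympos. Pure Math. XIII,
Part I, Amer. Math. Soc., 1971, 17--48.

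\bibitem[EHMR84]{EHMR} P. Erd\H{o}s, A. Hajnal, A. M\'at\'e and R. Rado,
\emph{Combinatorial Set Theory: Partition Relations for Cardinals},
North-Holland, 1984.

\bibitem[EHR65]{EHR} P. Erd\H{o}s, A. Hajnal and R. Rado, \emph{Partition
relations for cardinal numbers}, Acta Math. Acad. Sci. Hungar. \textbf{16}
(1965), 93--196.

\bibitem[GHS25]{GHS} S. Garti, Y. Hayut and S. Shelah, \emph{On a problem
of Erd\H{o}s and Hajnal}, arXiv:2502.16625.

\bibitem[Ri23]{Ri} A. Rinot, \emph{May the successor of a singular cardinal
be J\'onsson?}, arXiv:2312.08253.

\bibitem[Sh:g]{Sh:g} S. Shelah, \emph{Cardinal Arithmetic}, Oxford Logic
Guides 29, Oxford University Press, 1994.

\bibitem[Sh:1163]{Sh:1163} S. Shelah, \emph{Colouring of successor of
regular, again}, Acta Math. Hungar. \textbf{165} (2021), 192--202.

\bibitem[Sp57]{Sp} E. Specker, \emph{Teilmengen von Mengen mit Relationen},
Comment. Math. Helv. \textbf{31} (1957), 302--314.

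\bibitem[To87]{To} S. Todorcevic, \emph{Partitioning pairs of countable
ordinals}, Acta Math. \textbf{159} (1987), 261--294.

\bibitem[Tr84]{Tr} J. Tryba, \emph{On J\'onsson cardinals with uncountable
cofinality}, Israel J. Math. \textbf{49} (1984), 315--324.

\end{thebibliography}

\end{document}
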